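# Finite-valued Top-down Tree Transducers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A transducer is finite-valued when the number of outputs per input is uniformly bounded. Seidl showed in 1994 that this property is decidable for bottom-up tree transducers, and that it makes equivalence decidable. We obtain both results for the other classical model, the top-down tree transducer, with unrestricted copying and regular look-ahead. We first show that a $k$-valued top-down transducer is effectively a union of $k$ deterministic ones with look-ahead, which yields decidability of equivalence. Our main result is that finite valuedness of top-down tree transducers is decidable. We also show that it becomes undecidable for macro tree transducers.

## 1 Introduction

Top-down tree transducers, introduced by Rounds [16] and Thatcher [22], are the basic model of structural recursion on trees. A rule reads the root of the input, writes a piece of output, and calls states on the subtrees. One subtree may be called several times, and each call makes its own non-deterministic choices. A bottom-up transducer, in contrast, chooses first and copies afterwards. The two models are incomparable [4]. Both contain the one-way word transducers, so equivalence is undecidable for both [11].

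On words, the usual remedy is to bound the number of outputs per input. Finite valuedness of one-way transducers is decidable [23], and a $k$-valued one-way transducer is a union of $k$ single-valued ones [24, 18]. Filiot, Jecker, Löding, Muscholl, Puppis and Winter [9] extended both results to copyless streaming string transducers.

On trees, Seidl [20] established decidability of finite valuedness, decomposition, and decidability of equivalence for finite-valued bottom-up transducers. This covers top-down transducers that do not copy. For general top-down transducers the single-valued case is classical: single-valuedness is decidable [8], and single-valued transducers can be determinized using regular look-ahead [6]. To our knowledge, the finite-valued case has remained open. The next example shows why criteria designed for words do not carry over.

**Example 1.1.** Consider inputs $\sigma^n(e)$, the initial state $q$, and the rules
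$$
\begin{aligned}
q(\sigma(x))&\to f(q(x),g(d(x))) \;\mid\; f(d(x),g(q(x))), & q(e)&\to a,\\
d(\sigma(x))&\to f(d(x),g(d(x))), & d(e)&\to a.
\end{aligned}
$$
The state $q$ has two loops on the same input, and they advance in the output at different speeds. On words this would rule out finite valuedness. Here all $2^n$ runs produce the same tree. If the rule $q(e)\to a$ is replaced by $q(e)\to b$, they produce $2^n$ different trees.

**Contributions.** All top-down transducers below may use regular look-ahead [5]. We begin with a decomposition result.

**Theorem 1.2.** *From a $k$-valued top-down tree transducer one can compute $k$ deterministic top-down tree transducers whose union is equivalent to it.*

It has the following consequence.

**Theorem 1.3.** *Inclusion of an arbitrary top-down tree transducer in a finite-valued one is decidable. In particular, so is equivalence of finite-valued top-down tree transducers.*

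*Proof.* Proposition 3.2 decides $k$-valuedness, so we can find some $k$ for which the second transducer is $k$-valued. Decompose it by Theorem 1.2. Inclusion in a finite union of deterministic transducers is decidable, again by Proposition 3.2. ∎

Our main result concerns the case where no bound is given.

**Theorem 1.4.** *It is decidable whether a top-down tree transducer is finite-valued. If it is, the least bound on the number of outputs can be computed.*

The result fails if states may carry parameters, as they do in macro tree transducers [7].

**Theorem 1.5.** *Finite valuedness of macro tree transducers is undecidable, even when all input symbols have rank at most one.*

The strategy comes from [9], which builds on the notion of delay from [10]. We take three ideas from that work:

1. Runs are compared by how far each has advanced in the output at a given point of the input, with periodic output treated separately.
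2. Several runs are pumped together, so that a system of inequalities between their outputs stays true.
3. Runs with equal outputs are removed by a finite-state test.

Copying prevents us from using the lemmas of [9], so each idea needs a new implementation. We measure delay along a branch of the output. In place of word combinatorics we use linear algebra over a division ring, a technique that Harju and Karhumäki [13] introduced for multitape automata.

## 2 Preliminaries

**Trees and contexts.** Trees are finite and ranked, and their positions are words over the positive integers. The *size* $|s|$ of a tree is its number of nodes, and its *height* is the maximal length of a position. The subtree at $u$ is $s|_u$.

A *context* is a tree with exactly one hole $\Box$, which does not count towards its size. We write $C[s]$ for substitution and $CC'$ for composition. The map $s\mapsto C[s]$ is injective.

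**Top-down tree transducers.** A transducer $T$ has an input alphabet $\Sigma$, an output alphabet $\Gamma$, a finite set $Q$ of states, and an initial state $q_0$. Its look-ahead is a complete deterministic bottom-up automaton with state set $\Theta$. The state that this automaton reaches on $t$ is the *type* of $t$. Finally, $T$ has a finite non-empty set $\Delta$ of rules
$$q(\sigma(x_1{:}\tau_1,\dots,x_r{:}\tau_r))\to\zeta .$$
Here $\zeta$ is a tree over $\Gamma$ whose leaves may also be *calls* $p(x_i)$, with $p\in Q$. The rule *applies* to $t=\sigma(t_1,\dots,t_r)$ if each $t_i$ has type $\tau_i$.

The finite set $\mathrm{Out}(q,t)$ is defined inductively. Choose a rule for $q$ that applies to $t$, and replace each occurrence of a call $p(x_i)$, independently, by a member of $\mathrm{Out}(p,t_i)$. The transducer relates $t$ to the members of $\mathrm{Out}(q_0,t)$.

The transducer is *$k$-valued*, for $k\ge1$, if $|\mathrm{Out}(q_0,t)|\le k$ for all $t$. It is *finite-valued* if it is $k$-valued for some $k$. It is *deterministic* if no two rules have the same left-hand side.

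We say that $q$ is *defined* on $t$ if $\mathrm{Out}(q,t)\ne\emptyset$. By a subset construction, we assume that the type of $t$ determines which states are defined on it. We remove types that no tree has, and rules that contain an undefined call. Every applicable rule then yields an output. Let $R\ge1$ bound the number of calls in a right-hand side, and let $h_\Delta\ge1$ bound its height.

For each left-hand side in $\Delta$ we fix one *default* rule. Using only default rules gives the *default output* $\mathrm{def}(q,t)$, whenever $q$ is defined on $t$.

**Partial runs and threads.** For an input context $v$, we write $v:\tau\to\tau'$ if the hole is given type $\tau$ and the root then has type $\tau'$. Starting in state $q$, apply rules until all remaining calls refer to the hole, and label each such call by its state. The result is a tree over $\Gamma$ with additional *state leaves*. We call it a *partial run*, and write $\mathrm{Part}(q,v)$ for the finite set of these trees.

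Let $t$ have type $\tau$. The members of $\mathrm{Out}(q,v[t])$ are obtained from the $W\in\mathrm{Part}(q,v)$ by replacing each state leaf $p$ by a member of $\mathrm{Out}(p,t)$. Let $W[t]$ be the result when every state leaf receives its default output, and put
$$\mathrm{Def}(q,v,t)=\{W[t] : W\in\mathrm{Part}(q,v)\}.$$

A *thread* follows a downward path of the input. At each node it selects an applicable rule for its current state, together with one occurrence of a call on the next node. That call gives the next state. The *position* of the thread is the concatenation of the positions of the selected calls.

Suppose that a thread with position $\delta$ leads across $v$, from state $q$ at the root to state $p$ at the hole. Giving default outputs to all other calls yields a context $C$, with its hole at $\delta$, such that
$$C[\mathrm{Out}(p,t)]\subseteq \mathrm{Out}(q,v[t]). \tag{1}$$

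A pair $(q,\tau)$ is *reachable* if a thread leads from $q_0$ to $q$ across some context whose hole has type $\tau$. By (1), if $T$ is $k$-valued and $(q,\tau)$ is reachable, then $|\mathrm{Out}(q,t)|\le k$ for all $t$ of type $\tau$.

### 2.1 Pumping and linear algebra

Take non-commuting variables $e_1,e_2,\dots$ for the child indices, and one further variable for each symbol of $\Gamma$. The free $\mathbb Q$-algebra on these variables embeds in a division ring $\mathbb D$ [15]. Encode output trees by
$$\langle\gamma(s_1,\dots,s_r)\rangle=\gamma+e_1\langle s_1\rangle+\dots+e_r\langle s_r\rangle .$$
The monomials of $\langle s\rangle$ list the positions of $s$ with their labels, so the encoding is injective.

Column vectors form a right vector space over $\mathbb D$, and matrices act on the left. Let $z(t)\in\mathbb D^{|Q|+1}$ consist of the constant $1$ and the entries $\langle\mathrm{def}(p,t)\rangle$, with $0$ for undefined states.

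Substitution of trees is linear in this encoding. Thus, for $v:\tau\to\tau'$ and $W\in\mathrm{Part}(q,v)$, there are a row $a_W$ and a matrix $A_v$ such that
$$\langle W[t]\rangle=a_W\,z(t),\qquad z(v[t])=A_v\,z(t)\qquad\text{for all $t$ of type }\tau. \tag{2}$$

An *$r$-union* is a union of at least one and at most $r$ subspaces. By (2), a system of $r$ inequalities $W[t]\neq W'[t]$ says that $z(t)$ avoids a certain $r$-union.

**Lemma 2.1.** *Given $n$ and $r$, one can compute $L=L(n,r)$ with the following property. If $G_1,\dots,G_L\subseteq\mathbb D^n$ are $r$-unions and $z_i\notin G_i$ for all $i$, then $z_j\notin G_i$ for some $i<j$.*

*Proof.* Suppose not. Colour each pair $i<j$ by the index of a subspace of $G_i$ that contains $z_j$. For $L$ large enough, Ramsey's theorem gives a homogeneous set of $n+1$ indices. Each corresponding vector lies outside a subspace that contains all the later ones, and the last vector is non-zero. So these $n+1$ vectors are independent, which is impossible. ∎

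We first use the lemma to shorten inputs.

**Lemma 2.2.** *Let $D_1,\dots,D_l$ be deterministic transducers, and let $\mathcal L$ be a regular set of inputs on which all of them are defined. Given a set $J$ of pairs of indices, one can decide whether some $t\in\mathcal L$ satisfies $D_a(t)\neq D_b(t)$ for all $(a,b)\in J$.*

*Proof.* Form the disjoint union of the transducers, with a common look-ahead that also recognizes $\mathcal L$. Let $n$ be the dimension of its vectors $z(t)$, and put $L=L(n,|J|+1)$.

Let $t$ be a smallest solution. Suppose that a path contains nodes $u_1,\dots,u_L$ of the same type, listed from top to bottom. Apply (2) to the context above $u_i$. It gives a $(|J|+1)$-union $G_i$ such that replacing $t|_{u_i}$ by a tree $s$ of the same type yields a solution exactly when $z(s)\notin G_i$.

By Lemma 2.1, some $t|_{u_i}$ can be replaced by some $t|_{u_j}$ with $j>i$. This contradicts minimality. Hence $t$ has height at most $|\Theta|L$, and exhaustive search decides the problem. ∎

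Lengthening inputs is more delicate. On words, [9] uses Saarela's theorem [17] that a satisfiable inequality with one pumping parameter holds for almost all values of the parameter. Trees behave differently. Consider the rules
$$
\begin{aligned}
p_1(\sigma(x))&\to f(p_1(x),p_2(x)), & p_2(\sigma(x))&\to f(p_2(x),p_1(x)),\\
p'_1(\sigma(x))&\to f(p'_2(x),p'_1(x)), & p'_2(\sigma(x))&\to f(p'_1(x),p'_2(x)),
\end{aligned}
$$
where $p_1,p_1'$ output $a$ on $e$, and $p_2,p_2'$ output $b$. The relation "calls" between states is idempotent. Nevertheless, $p_1$ and $p_1'$ differ on $\sigma^n(e)$ exactly when $n$ is odd. We therefore only ask that inequalities hold infinitely often.

Fix a vector $z\in\mathbb D^n$ and an alphabet $B$. Suppose that each $b\in B$ carries an $n\times n$ matrix $A_b$ and an $r$-union $F_b$. For $w=b_1\cdots b_m$, put $A_w=A_{b_m}\cdots A_{b_1}$. Position $i$ of $w$ *succeeds* if $A_{b_1\cdots b_{i-1}}z\notin F_{b_i}$.

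**Lemma 2.3.** *Given $n$ and $r$, one can compute $N(n,r)$ with the following property. If some word has $N(n,r)$ successful positions, then there are a word $\alpha$ and a non-empty word $\lambda$, with first letter $b$, such that $A_\lambda^xA_\alpha z\notin F_b$ for infinitely many $x\in\mathbb N$.*

As in Jacob's factorization theorem for matrices over fields [14], the proof looks for a factor whose matrix has the same rank as its square.

*Proof.* Assume that no such $\alpha,\lambda$ exist. Call $w$ a *$(\rho,m)$-word* if $w=w_0w_1\cdots w_m$, where each $w_i$ with $i\ge1$ begins at a successful position and satisfies $\operatorname{rank}A_{w_i}\le\rho$.

A word with $m$ successful positions is an $(n,m)$-word. There is no $(0,2)$-word, because $0$ belongs to every $F_b$. It therefore suffices to prove the following step for $\rho\ge1$ and $L=L(n,rm)$:

> If there is a $(\rho,mL)$-word, then there is a $(\rho-1,m)$-word.

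Arrange the $mL$ factors into $m$ consecutive groups of $L$. Working from the last group to the first, we replace each group by a word of rank less than $\rho$ whose first position succeeds. A replacement does not affect the success of earlier positions.

Write the current word as $\alpha\,w_1\cdots w_L\,\beta$, where $w_1,\dots,w_L$ is the group being treated and $\beta$ consists of the groups already replaced. Put $z_i=A_{\alpha w_1\cdots w_{i-1}}z$. Consider reading $w_i\cdots w_L\beta$ from an arbitrary initial vector. Let $G_i$ be the set of initial vectors for which the first position of $w_i$, or of some replaced group, fails. Then $G_i$ is an $rm$-union, and $z_i\notin G_i$.

Lemma 2.1 gives $i<j$ with $z_j\notin G_i$. Replace the group by
$$w_1\cdots w_{j-1}\;w_i\cdots w_L .$$
The first positions of this group and of all later groups still succeed. The new group contains $\lambda\lambda$, where $\lambda=w_i\cdots w_{j-1}$. It remains to show that $\operatorname{rank}A_\lambda^2<\rho$.

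Otherwise $\operatorname{rank}A_\lambda^2=\operatorname{rank}A_\lambda=\rho$, so $A_\lambda$ restricts to an automorphism of its image $I$. Let $b$ be the first letter of $\lambda$. The vector $z_j=A_\lambda z_i$ lies in $I$, and it lies outside $F_b$ because $F_b\subseteq G_i$. By our assumption, there is a last $x$ for which $z'=A_\lambda^xz_j$ is outside $F_b$.

For $h\ge1$, put $z'_h=A_\lambda^hz'$ and $G'_h=A_\lambda^h(F_b\cap I)$. Injectivity on $I$ gives $z'_h\notin G'_h$. The choice of $x$ gives $z'_{h'}\in G'_h$ for all $h'>h$. This contradicts Lemma 2.1. ∎

### 2.2 Delay along output branches

Fix an input node and a branch of the output. A run produces an initial part of the branch and may then hand over to a call on that node. The depth of this hand-over plays the role of the weight at a cut in [10, 9]. The difference between the depths in two runs plays the role of the delay. We show that the possible hand-over positions are computed by a word transducer.

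For $v:\tau\to\tau'$, states $q,\eta$, and $S\subseteq Q$, define $\mathrm{Pos}_S(q,v,\eta)$ as follows. It contains $\delta$ if some $W\in\mathrm{Part}(q,v)$ has the state leaf $\eta$ at position $\delta$, and all its other state leaves are in $S$.

The *description* of $v$ is the word that lists, for each node on the path from the root to the hole, its label, the types of its children, and the index of the next child on the path.

**Lemma 2.4.** *For all $q,\eta,\tau,\tau',S$ one can construct a one-way word transducer $U(q,\tau',\eta,\tau,S)$ with the following behaviour. Its outputs on the description of any $v:\tau\to\tau'$ are the members of $\mathrm{Pos}_S(q,v,\eta)$. It has no outputs on other words.*

*Proof.* Let $S(v)$ be the set of states that have a partial run on $v$ with all state leaves in $S$. Then $S(\Box)=S$. Suppose that $v$ has the context $v'$ as its $i$-th child. Then $p\in S(v)$ exactly when some applicable rule for $p$ has all its calls on $x_i$ in $S(v')$. Calls on the other children are always defined.

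The word transducer guesses the type and the set $S(v')$ of the context $v'$ that remains to be read, and checks the guesses by this recurrence. It also follows a thread from $q$ to $\eta$. At each step it selects a rule and a call on $x_i$, checks that the other calls on $x_i$ have states in $S(v')$, and outputs the position of the selected call. ∎

**Theorem 2.5** ([23, 12]). *For one-way word transducers, finite valuedness is decidable, and so is $k$-valuedness for any given $k$.*

There are finitely many transducers $U(q,\tau',\eta,\tau,S)$. Hence we can compute a number $\kappa\ge1$ such that **each of them that is finite-valued is $\kappa$-valued**. We fix $\kappa$ from now on.

## 3 The Decomposition Theorem

A run may call the same state on the same node unboundedly often, with different results. We first reduce to boundedly many copies.

An *$m$-run* on $t$ assigns an *update* to every node. For each state $q$ defined at that node and each $i\in\{1,\dots,m\}$, the update chooses an applicable rule for $q$ and attaches an index in $\{1,\dots,m\}$ to every call in it. Bottom-up evaluation gives a value $\mathrm{val}_u(q,i)\in\mathrm{Out}(q,t|_u)$ at each node $u$.

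The $m$-runs form a regular tree language over a finite alphabet. The value of $(q_0,i)$ at the root is computed from the $m$-run by a deterministic top-down transducer.

**Lemma 3.1.** *Every input $t$ has an $m$-run such that, for each node $u$ and each state $q$ defined there, the values $\mathrm{val}_u(q,i)$ comprise $\min(m,|\mathrm{Out}(q,t|_u)|)$ distinct trees.*

*Proof.* We construct the updates from the leaves upwards. Suppose that some applicable rule for $q$ has a call with at least $m$ outputs. Then the corresponding child lists $m$ distinct values, and varying this one call gives $m$ distinct values for $q$.

Otherwise, the children list all outputs of all calls in the applicable rules. The update can then produce any members of $\mathrm{Out}(q,t|_u)$ that we wish. ∎

**Proposition 3.2.** *Given $T$ and $k$, one can decide whether $T$ is $k$-valued. Given also deterministic transducers $D_1,\dots,D_k$, one can decide whether $T$ is included in their union.*

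*Proof.* By Lemma 3.1, $T$ is not $k$-valued exactly when some $(k+1)$-run has pairwise distinct root values for $q_0$. Similarly, inclusion fails exactly when some root value for $q_0$, in some $(k+1)$-run on an input $t$, differs from every $D_j(t)$ that is defined.

Lemma 2.2 decides both conditions. For the second, we try every index of a root value and every set of defined $D_j$. This is possible because their domains are regular. ∎

It remains to remove duplicate values by a finite-state test. This is the role of the covers in [18, 9]. We obtain the test from the linear Zariski topology of Bell and Smertnig [1]. Algebraic invariants were used for the equivalence of deterministic tree-to-string transducers in [21].

Call a subset of $\mathbb D^n$ *closed* if it is a finite union of affine subspaces. Closed sets satisfy the descending chain condition, so every set has a closure. Since $\mathbb D$ is infinite, an affine subspace contained in a finite union of affine subspaces is contained in one of them. The maximal affine subspaces of a closed set are its *components*.

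**Proof of Theorem 1.2.** Let $T$ be $k$-valued, and put $m=|\Delta|k^R$. For each type $\tau$, let $V_\tau$ be the set of vectors $(\langle\mathrm{val}(q,i)\rangle)_{q,i}$ at the roots of $m$-runs on inputs of type $\tau$. Undefined states contribute $0$.

An update acts as an affine map from $V_{\tau_1}\times\dots\times V_{\tau_r}$ to $V_\tau$. Taking closures in one argument at a time shows that it maps the product of the closures into $\overline{V_\tau}$. The image of a product of components is an affine subspace, so it lies in a single component.

Let $Z$ be a component of $\overline{V_\tau}$, and let $(q,\tau)$ be reachable. Among any $k+1$ coordinates $(q,i)$, two agree at each point of $V_\tau$. This condition defines a closed set, so two of these coordinates agree on all of $Z$. We can therefore choose $k$ *representative* indices, possibly with repetitions, such that every coordinate $(q,i)$ agrees on $Z$ with a representative one.

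Define a deterministic bottom-up automaton whose states are the pairs $(\tau,Z)$. Suppose that a node has type $\tau$ and that its children have states $(\tau_j,Z_j)$. Fix an update that lists, for each defined $q$ with $(q,\tau)$ reachable, every combination of an applicable rule with representative indices for its calls. These calls are reachable too, and there are at most $m$ combinations. The update is arbitrary on other states. The automaton moves to a pair $(\tau,Z)$ such that $Z$ contains the image of $Z_1\times\dots\times Z_r$.

This determines one $m$-run on each input. By induction, the vector at each node lies in the component assigned to that node, and it lists all outputs of each reachable state.

For $l=1,\dots,k$, let $D_l$ use this automaton as its look-ahead and the pairs $(q,i)$ as its states. It follows the chosen updates. Its initial state behaves like $(q_0,i)$, where $i$ is the $l$-th representative at the root. The union of the $D_l$ is equivalent to $T$.

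For effectiveness, observe that each $D_l$ is a *selection* of $T$: its types and states map to those of $T$, in such a way that its initial state maps to $q_0$ and its rules map to rules. Every selection is included in $T$. Enumerate the $k$-tuples of deterministic selections, and test the converse inclusion by Proposition 3.2. The construction above shows that this search terminates. ∎

## 4 Finite valuedness

We identify two obstructions to finite valuedness. In the first, a choice between two outputs can be made at unboundedly many output positions. In the second, a single iteration of a loop repeatedly offers many outputs. The second takes the place of the divergent W-patterns of [9].

**Definition 4.1.** A *scattered choice* consists of a reachable pair $(q,\tau')$, a state $\eta$, and a tree $t$ of some type $\tau$, such that $|\mathrm{Out}(\eta,t)|\ge2$ and $U(q,\tau',\eta,\tau,Q)$ is not finite-valued.

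**Definition 4.2.** A *loop* consists of a reachable pair $(q,\tau)$, a context $v:\tau\to\tau$, and a thread from $q$ to $q$ across $v$. It is *$M$-wide* if, for some tree $t$ of type $\tau$,
$$|\mathrm{Def}(q,v,v^x[t])|\ge M\quad\text{for infinitely many }x.$$

Put $H=h_\Delta\,|Q|\,|\Theta|\,(|Q|+1)$. Fix a number $M$ that exceeds both $|Q|\kappa$ and the number of trees of height at most $H$ over $\Gamma$ with state leaves.

**Theorem 4.3.** *From $T$ one can compute a number $K$ such that the following are equivalent:*

1. *$T$ is finite-valued;*
2. *$T$ has no scattered choice and no $M$-wide loop;*
3. *$T$ is $K$-valued.*

The implication from 3 to 1 is trivial. Section 4.2 proves that 1 implies 2. Section 4.3 defines $K$ and proves that 2 implies 3.

### 4.1 Effectiveness of finite valuedness

**Proof of Theorem 1.4.** Compute $K$, and test $K$-valuedness by Proposition 3.2. By Theorem 4.3, this decides finite valuedness. If the answer is positive, testing each $k\le K$ gives the least bound. ∎

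### 4.2 A necessary condition for finite valuedness

Throughout this subsection $T$ is $k$-valued. The number $k$ is arbitrary, and $\kappa$ and $M$ do not depend on it.

**Lemma 4.4.** *$T$ has no scattered choice.*

*Proof.* For trees $s\neq s'$, consider the common positions $\pi$ such that $s$ and $s'$ agree outside the subtree at $\pi$. The root is such a position. No two such positions are incomparable, since that would force $s=s'$. Let $\mathrm{core}(s,s')$ be the longest one. If $C$ has its hole at $\delta$, then
$$\mathrm{core}(C[s],C[s'])=\delta\cdot\mathrm{core}(s,s').$$

Let $(q,\tau')$ be reachable, let $t$ have type $\tau$, and let $s\ne s'$ belong to $\mathrm{Out}(\eta,t)$. Take any $v:\tau\to\tau'$. Each $\delta\in\mathrm{Pos}_Q(q,v,\eta)$ gives a context $C$ with its hole at $\delta$ such that $C[s]$ and $C[s']$ belong to $\mathrm{Out}(q,v[t])$. This pair of outputs determines $\delta$. Hence $U(q,\tau',\eta,\tau,Q)$ is $k^2$-valued. ∎

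In Example 1.1, differences between hand-over positions are hidden by other large calls. The next lemma shows that they become visible when the other calls are small.

**Lemma 4.5.** *Let $(q,\tau')$ be reachable. Suppose that there are trees $t_1,t_2,\dots$ of type $\tau$ and a constant $B$ such that, on $t_j$, the state $\eta$ has an output of height at least $j$, and every $p\in S$ has an output of height at most $B$. Then $|\mathrm{Pos}_S(q,v,\eta)|\le\kappa$ for all $v:\tau\to\tau'$.*

*Proof.* Fix $v$. Choose $j$ larger than $B$ plus the height of every member of $\mathrm{Part}(q,v)$, and choose $c\in\mathrm{Out}(\eta,t_j)$ of height at least $j$.

For each $\delta\in\mathrm{Pos}_S(q,v,\eta)$, take a partial run witnessing this, and give outputs of height at most $B$ to its other state leaves. We obtain a context $C_\delta$ of height less than $j$, with $C_\delta[c]\in\mathrm{Out}(q,v[t_j])$.

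Suppose that $C_\delta[c]=C_{\delta'}[c]$ with $\delta\neq\delta'$. If the two positions are comparable, then $c$ is a proper subtree of itself. If they are incomparable, then $c$ is a subtree of $C_\delta$, whose height is too small. Both are impossible, so there are at most $k$ positions.

Thus $U(q,\tau',\eta,\tau,S)$ is finite-valued. By the choice of $\kappa$, it is $\kappa$-valued. ∎

We now exclude wide loops, beginning with those whose thread produces no output.

**Lemma 4.6.** *A loop whose thread has empty position is not $M$-wide.*

*Proof.* Let $q,\tau,v$ be the data of the loop. We show that all members of $\mathrm{Part}(q,v)$ have height at most $H$. There are then fewer than $M$ of them.

Suppose that a partial run has a branch of length greater than $H$. This branch is produced by rules at successive nodes of $v$, each contributing at most $h_\Delta$ edges. So more than $|Q||\Theta|(|Q|+1)$ of these nodes contribute an edge. Label each such node by:

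- the state that produces the branch there;
- its type;
- the state of the loop's thread there, or $\bot$ if the node is off the path to the hole.

Two nodes have the same label. Repeating the part of $v$ between them $h$ times gives a context $v_h:\tau\to\tau$. It still has a thread from $q$ to $q$ with empty position. It also has a thread from $q$ to a defined call, with a position of length at least $h$.

By (1), for every $t$ of type $\tau$, the set $\mathrm{Out}(q,v_h[t])$ contains $\mathrm{Out}(q,t)$ and also a tree of height at least $h$. For large $h$ the inclusion is strict. Repeating this step produces more than $k$ outputs, a contradiction. ∎

For the remaining loops, we show that many outputs force many hand-over positions on one branch. Any two of these positions force the output along that branch to be periodic, and Lemma 4.5 then applies.

**Lemma 4.7.** *A loop whose thread has non-empty position is not $M$-wide.*

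*Proof.* Suppose otherwise. Let $y$ be the position of the thread, and put $t_x=v^x[t]$. Since $\mathrm{Part}(q,v)$ is finite, there are $W_1,\dots,W_M\in\mathrm{Part}(q,v)$ and an infinite set $X\subseteq\mathbb N$ such that the trees $W_d[t_x]$ are pairwise distinct for each $x\in X$.

*A common context.* By (1), the thread gives contexts $C_x$, with their holes at $y$, that map $\mathrm{Out}(q,t_x)$ injectively into $\mathrm{Out}(q,t_{x+1})$. These sets have at most $k$ elements, so the maps are bijective for large $x$. Identify the sets along these bijections. The tuple $(W_d[t_x])_d$ then takes finitely many values, and we shrink $X$ to an infinite set on which it is constant.

Let $x_0=\min X$ and $s_d=W_d[t_{x_0}]$. For all $x\in X$ and all $d$,
$$W_d[t_x]=E_x[s_d],\qquad\text{where } E_x=C_x\cdots C_{x_0+1}. \tag{3}$$
The hole of $E_x$ is at $y^{x-x_0}$. From now on we only consider $x\in X$ for which this position is longer than the heights of all the $W_d$.

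*Many hand-over positions.* By (3), the branch $y^\omega$ meets a state leaf of each $W_d$. Let $\delta_d$ be its position and $\eta_d$ its state.

Suppose that $(\delta_d,\eta_d)=(\delta_{d'},\eta_{d'})$. Then $W_d[t_x]$ and $W_{d'}[t_x]$ have the same subtree at $\delta_d$. By (3) they also agree outside that subtree, so $d=d'$.

Since $M>|Q|\kappa$, some state $\eta$ occurs with more than $\kappa$ distinct positions. Keep only the corresponding indices $d$. At least two remain, and we number them so that $\pi=|\delta_2|-|\delta_1|$ is positive.

*Periodicity.* Write $E_x=\Lambda_1\cdots\Lambda_\ell$, where each *layer* $\Lambda_e$ has its hole at depth one. We claim that
$$\Lambda_{e+1}\cdots\Lambda_\ell[s_1]=\Lambda_{e+\pi+1}\cdots\Lambda_\ell[s_2]\qquad\text{for }|\delta_1|\le e\le\ell-\pi. \tag{4}$$
For $e=|\delta_1|$, both sides equal $\mathrm{def}(\eta,t_x)$. Whenever (4) holds for $e$, comparing sizes gives
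$$|\Lambda_{e+1}|+\dots+|\Lambda_{e+\pi}|=|s_2|-|s_1|<|s_2|. \tag{5}$$
Suppose also that $e<\ell-\pi$. The right side of (4) has the immediate subtree $\Lambda_{e+\pi+2}\cdots\Lambda_\ell[s_2]$, whose size is at least $|s_2|$. By (5), the only immediate subtree of the left side that can be this large is the one at the hole of $\Lambda_{e+1}$. So these two subtrees are equal, which is (4) for $e+1$. This proves the claim.

By (5), all layers of $E_x$ after the first $|\delta_1|$ have size less than $|s_2|$. The same holds for a much larger $x'\in X$. The layers of $E_x$ are the last layers of $E_{x'}$, so *every* layer of $E_x$ has size less than $|s_2|$.

*Conclusion.* Let $S$ be the set of states that occur in some remaining $W_d$ at a position other than $\delta_d$. Such a position branches off $y^\omega$ above $\delta_d$. By (3), for each $p\in S$, the tree $\mathrm{def}(p,t_x)$ lies within a layer of $E_x$. Its height is therefore less than $|s_2|$.

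On the other hand, $\mathrm{def}(\eta,t_x)$ has height at least $|y|(x-x_0)-|\delta_1|$, which is unbounded as $x$ ranges over $X$. Lemma 4.5 gives $|\mathrm{Pos}_S(q,v,\eta)|\le\kappa$. But this set contains all the remaining $\delta_d$, a contradiction. ∎

Lemmas 4.4, 4.6 and 4.7 prove that condition 1 of Theorem 4.3 implies condition 2.

### 4.3 A sufficient condition for finite valuedness

We no longer assume that $T$ is finite-valued. We first show that, without scattered choices, a large set of outputs contains many that use only default outputs below a given node. Put
$$\Phi(c)=M\,(|Q|c+1)^{|Q|\kappa}.$$

**Lemma 4.8.** *Suppose that $T$ has no scattered choice. Let $v:\tau\to\tau'$, let $(q,\tau')$ be reachable, and let $t$ have type $\tau$. Assume that each state occurring in $\mathrm{Part}(q,v)$ has at most $c$ outputs on $t$. If $|\mathrm{Out}(q,v[t])|\ge\Phi(c)$, then $|\mathrm{Def}(q,v,t)|\ge M$.*

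*Proof.* Let $\Pi$ be the union of the sets $\mathrm{Pos}_Q(q,v,\eta)$ over all $\eta$ with at least two outputs on $t$. As there is no scattered choice, $|\Pi|\le|Q|\kappa$.

Every member of $\mathrm{Out}(q,v[t])$ arises from a member of $\mathrm{Def}(q,v,t)$ by replacing subtrees at some positions of $\Pi$. At each position we either make no replacement or use one of at most $|Q|c$ trees. Hence
$$|\mathrm{Out}(q,v[t])|\le|\mathrm{Def}(q,v,t)|\cdot(|Q|c+1)^{|Q|\kappa}. \qquad ∎$$

We can now define $K$. Let $N=N(|Q|+1,M^2)$ be given by Lemma 2.3. Choose $m$ such that every colouring of the pairs from $\{0,\dots,m\}$ with $|\Theta||Q|$ colours has a homogeneous set of size $2N+3$. Put
$$B_0=|\Delta|,\qquad B_{i+1}=|\Delta|\,\Phi(B_i)^R,\qquad K=B_m.$$

**Lemma 4.9.** *If $T$ has no scattered choice and is not $K$-valued, then it has an $M$-wide loop.*

*Proof.* Fix an input $t$ with more than $K$ outputs. For a node $u$, let $\nu(u)$ be the maximum of $|\mathrm{Out}(p,t|_u)|$ over the states $p$ in which a thread from $q_0$ at the root can reach $u$. Put $\nu(u)=0$ if there is no such state.

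*Nodes with rapidly growing output sets.* Follow a path from the root to a leaf, always moving to a child with maximal $\nu$. By (1), $\nu$ does not increase along this path. If $u'$ follows $u$ on the path, then
$$\nu(u)\le|\Delta|\max(1,\nu(u'))^R.$$
At the leaf we have $\nu\le|\Delta|$.

Let $u_0$ be the lowest node on the path with $\nu\ge1$. Let $u_{i+1}$ be the lowest one with $\nu\ge\Phi(\nu(u_i))$, which lies strictly above $u_i$. Induction gives $\nu(u_i)\le B_i$. Since the root has $\nu>K$, all of $u_0,\dots,u_m$ exist.

*A common state.* For each $i$, choose a thread $\theta_i$ from $q_0$ at the root to a state attaining $\nu(u_i)$. Colour the pair $i<j$ by the type of $u_i$ and the state of $\theta_i$ at $u_j$. Pass to a homogeneous subsequence, renumbered $u_0,\dots,u_{2N+2}$, with colour $(\tau,q)$. We still have $\nu(u_{i+1})\ge\Phi(\nu(u_i))$.

For $b=1,\dots,N$, let $s_b=t|_{u_{2b-1}}$, and let $v_b:\tau\to\tau$ be the context with root $u_{2b+1}$ and hole $u_{2b-1}$. The thread $\theta_0$ shows that $(q,\tau)$ is reachable, and that each $v_b$ has a thread from $q$ to $q$. Applying (1) to $\theta_{2b}$ gives
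$$|\mathrm{Out}(q,v_b[s_b])|\ \ge\ \nu(u_{2b})\ \ge\ \Phi(\nu(u_{2b-1})).$$

Every state occurring in $\mathrm{Part}(q,v_b)$ is reached at $u_{2b-1}$ by a thread from the root. So it has at most $\nu(u_{2b-1})$ outputs on $s_b$. Lemma 4.8 gives partial runs $W_{b,1},\dots,W_{b,M}\in\mathrm{Part}(q,v_b)$ such that the trees $W_{b,d}[s_b]$ are pairwise distinct.

*Simultaneous pumping.* Apply Lemma 2.3 to the alphabet $\{1,\dots,N\}$, with
$$z=z(s_1),\qquad A_b=A_{v_b},\qquad F_b=\bigcup_{d<d'}\ker\big(a_{W_{b,d}}-a_{W_{b,d'}}\big).$$
Since $s_{b+1}=v_b[s_b]$, every position of the word $1\,2\cdots N$ succeeds. We obtain words $\alpha$ and $\lambda$. Let $b$ be the first letter of $\lambda$.

For a word $w=b_1\cdots b_j$, write $v_w=v_{b_j}\cdots v_{b_1}$. Put $v=v_\lambda$ and $t_x=v^x[v_\alpha[s_1]]$. By (2), the trees $W_{b,d}[t_x]$ are pairwise distinct for infinitely many $x$.

Finally, write $v=v'v_b$. Both factors have a thread from $q$ to $q$, so $v$ carries a loop. Follow such a thread across $v'$, continue it with $W_{b,d}$, and use default rules for all other calls. This shows that $\mathrm{Def}(q,v,t_x)$ contains $C[W_{b,d}[t_x]]$, for a context $C$ that does not depend on $d$. Hence the loop is $M$-wide. ∎

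This proves that condition 2 implies condition 3, and completes the proof of Theorem 4.3.

### 4.4 Undecidability for macro tree transducers

In a macro tree transducer [7], a state may have parameters that hold output trees. Right-hand sides may use the parameters, and calls may be nested in parameter positions.

We reduce from *reset counter systems*. Such a system has finitely many control states and counters, and the counters start at zero. Each transition increments, decrements or resets one counter. A path from the initial control state is *legal* if it never decrements a counter that is zero. It is undecidable whether the counter values on legal paths are bounded [3].

Following an idea used for polynomial automata in [2], we maintain a difference that vanishes permanently after an illegal step. There it is multiplied by a counter value. Here substitution into lists has the same effect.

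**Proof of Theorem 1.5.** Add a control state that can be entered from every old state by an increment. Give it a decrementing self-loop for each counter, and call these loops *marked*. The original system is bounded exactly when the number of marked transitions on legal paths is bounded.

Encode a sequence of transitions $d_1\cdots d_n$ as the input $\#(d_n(\cdots d_1(\bot)\cdots))$. The output alphabet has a binary symbol $f$ and constants $a,b$. For each counter $c$, use states $L_c,R_c$ with parameters $y,z,e$ and the following right-hand sides.

| Input symbol | $L_c$ | $R_c$ |
|---|---|---|
| $\bot$, or reset of $c$ | $f(y,e)$ | $f(y,e)$ |
| increment of $c$ | $f(z,L_c(x,y,z,e))$ | $R_c(x,y,z,f(z,e))$ |
| decrement of $c$ | $L_c(x,y,z,f(z,e))$ | $f(z,R_c(x,y,z,e))$ |
| any other transition | $L_c(x,y,z,e)$ | $R_c(x,y,z,e)$ |

Read $f$ as a list constructor. Suppose that $c$ has been incremented $i$ times and decremented $j$ times since its last reset, or since the start. Then $L_c$ and $R_c$ produce the lists $z^i\,y\,z^j$ and $z^j\,y\,z^i$, each terminated by $e$. These lists are equal exactly when $i=j$ or $y=z$.

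Next, use states $S_1,S_2$ without parameters. On $\bot$ they output $a$ and $b$, respectively. On a decrement $d$ of $c$, their rules are
$$S_1(d(x))\to L_c(x,S_1(x),S_2(x),a),\qquad S_2(d(x))\to R_c(x,S_1(x),S_2(x),a).$$
On other transitions, $S_i(d(x))\to S_i(x)$. By induction, their outputs differ exactly when no decrement has been applied to a zero counter.

Finally, use a state $P_p$ for each control state $p$, with initial rules
$$q_0(\#(x))\to P_p(x,S_1(x),S_2(x)).$$
For an unmarked transition $d$ from $p$ to $p'$, add the rule $P_{p'}(d(x),y,z)\to P_p(x,y,z)$. For a marked one, add
$$P_{p'}(d(x),y,z)\to f(y,P_p(x,y,z))\;\mid\; f(z,P_p(x,y,z)).$$
For the initial control state $p$, add $P_p(\bot,y,z)\to a$. All parameters are computed deterministically, so the order of evaluation does not matter.

An input that encodes no path from the initial state has no output. An illegal path has one output. A legal path with $l$ marked transitions has $2^l$ outputs. So the transducer is finite-valued exactly when the counter system is bounded. ∎

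**Remark 4.10.** The construction also shows that equivalence of deterministic macro tree transducers is Ackermann-hard. Fix a target control state. For $i=1,2$, pass $S_i(x)$ as the only parameter to the state $P_p$ of the target. Let the states $P_p$ check the path and output this parameter at $\bot$. The two resulting transducers differ exactly when a legal path reaches the target. This reachability problem is Ackermann-hard [19].

## 5 Conclusion

Finite-valued top-down tree transducers share the three main properties of finite-valued word transducers and bottom-up tree transducers. They decompose into single-valued transducers (Theorem 1.2), their equivalence is decidable (Theorem 1.3), and membership in the class is decidable (Theorem 1.4). None of these results needs a restriction on copying. With parameters, membership becomes undecidable (Theorem 1.5).

**Further questions.** Our proof gives no elementary bound on $K$, because Lemma 2.3 applies Ramsey's theorem once for each possible rank. The largest possible finite valuedness, and the complexity of the decision problem, remain to be determined.

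We also do not settle finite valuedness for top-down tree-to-string transducers. Concatenation is not linear in the encoding of Section 2.1, so a different form of Lemma 2.3 would be needed.
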